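\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\far}{\operatorname{far}}

\title{Tree Drawings with Optimal Width--Height Tradeoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, all the grids on which a given tree has a planar straight-line drawing. For an absolute constant $C$ and every tree of size $n$, pathwidth $p$, and arbitrary degree, we prove that
\begin{enumerate}
\item the tree can be drawn on every $W\times H$ grid with $WH\ge Cn$ and $\min\{W,H\}\ge Cp$, and both conditions are necessary up to the value of $C$;
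\item more generally, it can be drawn on the integer points of every convex set with area at least $Cn$ and lattice width at least $Cp$;
\item both drawings can be made order-preserving if $Cp$ is replaced by $Cp^3$.
\end{enumerate}
In particular, every ordered tree fits on an $O(\sqrt n)\times O(\sqrt n)$ grid. The previous bounds for unordered trees, by Chan (2018), were area $n2^{O(\sqrt{\log\log n\log\log\log n})}$ on a narrow grid and area $n2^{O(\sqrt{\log n\log\log n})}$ on a square grid.
\end{abstract}

\section{Introduction}

A basic question in graph drawing asks how large a grid must be to hold a given graph; see Di Battista and Frati's survey~\cite{DF}. In this paper, a \emph{drawing} maps the vertices to distinct integer points and the edges to straight segments that meet only at common endpoints. The $W\times H$ grid is $\{1,\ldots,W\}\times\{1,\ldots,H\}$, and its \emph{area} is $WH$. Since a page or a screen has a fixed shape, one would like to know not just the least area but all feasible pairs $(W,H)$. We study this question for trees. Throughout, the tree has $n\ge2$ nodes and pathwidth $p$, so that $1\le p=O(\log n)$.

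\subsection{Drawing arbitrary trees}

There are two known obstructions to drawing a tree on a $W\times H$ grid. Counting points gives $WH\ge n$. Also, a drawing needs at least $p$ rows and $p$ columns~\cite{FLW}. The second bound can be matched within a constant factor when the other dimension is unrestricted~\cite{Sud}.

The classical recursive algorithm~\cite{Shi,CDP} uses an $n\times O(\log n)$ grid. Linear area with a choice of aspect ratio was obtained by Garg and Rusu for binary trees~\cite{GRbin} and for degree $O(n^{1/2-\varepsilon})$~\cite{GRgen}, and earlier, with bends allowed, by Garg, Goodrich, and Tamassia~\cite{GGT} for degree $O(n^{1-\varepsilon})$.

For unrestricted degree, the best published result we know is Chan's~\cite{Chan}. For any $A$ between $\log n$ and $n$, he obtains width $O(A)$ and height $(n/A)2^{O(\sqrt{\log A\log\log A})}$. The area is $n2^{O(\sqrt{\log\log n\log\log\log n})}$ at the narrow end of this range. On a square grid it exceeds $n$ by more than any polylogarithmic factor.

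\paragraph{New results.}
We show that the two obstructions are the only ones, up to a constant factor: every tree can be drawn on every grid with $WH\ge Cn$ and $\min\{W,H\}\ge Cp$. Thus, for each individual tree and each width $W\ge Cp$, the minimum height is
\[ \Theta(n/W+p). \]
This gives linear area over the entire possible range of aspect ratios (see Table~\ref{tab}). The grid may even be replaced by any convex set, with lattice width taking the role of $\min\{W,H\}$. These results are proved in Section~\ref{sec:general}.

\begin{table}[t]
\centering
\begin{tabular}{l|ll|ll}
 & \multicolumn{2}{l|}{non-order-preserving} & \multicolumn{2}{l}{order-preserving}\\ \hline
best shape & $O(n\log n)$ & \cite{Shi,CDP} & $O(n\log n)$ & \cite{GRord}\\
 & $n2^{O(\sqrt{\log\log n\log\log\log n})}$ & \cite{Chan} & & \\
 & $\Theta(n)$ & {\bf new} & $\Theta(n)$ & {\bf new}\\ \hline
square grid & $n2^{O(\sqrt{\log n\log\log n})}$ & \cite{Chan} & & \\
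 & $\Theta(n)$ & {\bf new} & $\Theta(n)$ & {\bf new}\\ \hline
$\Theta(n)$ area holds for & $\min\{W,H\}\ge Cp$ & {\bf new} & $\min\{W,H\}\ge Cp^3$ & {\bf new}
\end{tabular}
\caption{Area bounds for straight-line drawings of trees of arbitrary degree.}\label{tab}
\end{table}

\subsection{Drawing ordered trees}

An \emph{ordered} tree comes with a cyclic order of the edges at each node, and an \emph{order-preserving} drawing realizes these orders counterclockwise. Garg and Rusu~\cite{GRord} gave such drawings with area $O(n\log n)$, and Batzill and Biedl~\cite{BB} gave them on an $n\times 3p$ grid. For binary trees, Chan~\cite{Chan} obtained area $n2^{O(\log^*n)}$, with width--height tradeoffs.

\paragraph{New results.}
In Section~\ref{sec:ordered} we obtain order-preserving drawings of arbitrary trees on every grid with $WH\ge Cn$ and $\min\{W,H\}\ge Cp^3$, and likewise in convex sets. The area is optimal. We do not know whether $p^3$ can be lowered to $p$.

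\paragraph{Techniques.}
From Chan~\cite{Chan} we take the idea of giving each subtree a narrow sector at its parent and studying the lattice inside that sector in an affine-invariant way. The difficulty is that a sector of large area may have all its integer points on a few lines. Chan extracts an affine grid from each sector, and this loses at least a constant factor in every round of his bootstrapping.

We never leave the class of triangles. We measure a triangle by its \emph{capacity}, which is its area outside the worst lattice strip through the apex. Only one direction of strips can cover much of a triangle. As a result, capacity is almost additive when a triangle is cut into sectors, and the total loss over the whole recursion is a constant factor. Section~\ref{sec:lattice} develops these tools.

Our decomposition of the tree into paths is the one underlying the classical algorithm, in the version based on rooted pathwidth studied by Biedl~\cite{Bie}. For ordered trees, each path travels repeatedly between the two ends of its region, as in the ``battlement curves'' of Batzill and Biedl~\cite{BB}. Turning around wastes area in our setting, so we turn rarely, and only at nodes carrying small subtrees.

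\section{Dividing a Triangle on the Lattice}\label{sec:lattice}

\subsection{Preliminaries}

All convex sets are compact with nonempty interior, and $|K|$ is the area of $K$. A \emph{form} is a function $\phi(x,y)=ax+by$ with $a,b$ coprime integers. Let $w_\phi(K)=\max_K\phi-\min_K\phi$. The \emph{lattice width} of $K$ is $w(K)=\min_\phi w_\phi(K)$, and a form attaining it is called \emph{thinnest}. A \emph{$\phi$-strip of radius $u$} is a set $\{z:|\phi(z)-t|<u\}$ with $t$ real.

\begin{fact}\label{fact:basic}
Let $K$ be a convex set.
\begin{itemize}
\item[(a)] If $w(K)\ge3$, the interior of $K$ contains an integer point.
\item[(b)] If $\psi\neq\pm\phi$ are forms, then $|K|\le w_\phi(K)\,w_\psi(K)$.
\item[(c)] A $\phi$-strip of radius $u$ covers area at most $4u|K|/w_\phi(K)$ of $K$.
\end{itemize}
\end{fact}
\begin{proof}
Hurkens~\cite{Hur} proved that a convex set with no interior integer point has lattice width at most $1+2/\sqrt3$, which gives (a). The map $(\phi,\psi)$ has nonzero integer determinant and sends $K$ into a $w_\phi(K)\times w_\psi(K)$ rectangle, which gives (b). For (c), the density of the area of $K$ with respect to $\phi$ is a nonnegative concave function on an interval of length $w_\phi(K)$. Its maximum is therefore at most $2|K|/w_\phi(K)$.
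\end{proof}

Each triangle will have a distinguished corner, its \emph{apex}, which need not be an integer point. We write $\Delta=(o,I)$ for the triangle with apex $o$ and opposite side, or \emph{base}, $I$. A \emph{sector} of $\Delta$ is a triangle $(o,I')$ with $I'\subseteq I$. The \emph{altitude} of a point in $\Delta$ is its distance from the line of $I$, scaled so that $o$ has altitude~1.

\subsection{Capacity}

For $\Delta=(o,I)$ and $u>0$, define
\[
\far_{\phi,u}(\Delta)=\bigl|\{z\in\Delta: |\phi(z-o)|\ge u\}\bigr|,
\qquad
\capa_u(\Delta)=\inf_\phi\,\far_{\phi,u}(\Delta).
\]
Clearly $\capa_u$ is nonincreasing in $u$. We also have three simple properties, the second by Fact~\ref{fact:basic}(c):
\begin{itemize}
\item[(P1)] If $\capa_u(\Delta)>0$, then $w(\Delta)\ge u$.
\item[(P2)] If $w(\Delta)\ge 8u$, then $\capa_u(\Delta)\ge|\Delta|/2$.
\item[(P3)] If $\Delta'$ is $\Delta$ scaled by $\lambda>0$ about its apex, then $\capa_{\lambda u}(\Delta')=\lambda^2\capa_u(\Delta)$.
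\end{itemize}
The next observation lets us keep track of a single form inside a triangle.

\begin{obs}\label{obs:one}
Suppose that $M=\capa_u(\Delta)\ge32u^2$, and let $\phi$ be a thinnest form of $\Delta$. For every triangle $\Delta'\subseteq\Delta$, with any apex, and every $0<u'\le u$,
\[
\capa_{u'}(\Delta')\ \ge\ \min\bigl\{\far_{\phi,u'}(\Delta'),\ |\Delta'|-6u\sqrt M\bigr\}.
\]
\end{obs}
\begin{proof}
It suffices to show that for $\psi\ne\pm\phi$, a $\psi$-strip of radius $u$ covers area at most $6u\sqrt M$ of $\Delta$. Fact~\ref{fact:basic}(b) gives $|\Delta|\le w(\Delta)w_\psi(\Delta)\le w_\psi(\Delta)^2$. By Fact~\ref{fact:basic}(c), the covered area is at most
\[
4u|\Delta|/w_\psi(\Delta)\ \le\ 4u\min\{w(\Delta),\sqrt{|\Delta|}\}.
\]
If $w(\Delta)\le8u$, this is at most $32u^2\le6u\sqrt M$. Otherwise $|\Delta|\le2M$ by (P2), and it is at most $4u\sqrt{2M}\le6u\sqrt M$.
\end{proof}

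\subsection{Splitting and descending}

A \emph{demand} is a pair $(m,u)$ of reals with $u\ge1$ and $m\ge(200u)^4$. A triangle $\Delta$ \emph{meets} it if $\capa_u(\Delta)\ge m$. We use two operations on triangles. The first serves any number of demands, of any sizes, in a prescribed order.

\begin{lemma}[Splitting]\label{lem:split}
Let $(m_1,u_1),\ldots,(m_r,u_r)$ be demands, and let $u=\max_iu_i$. If
\[ \capa_u(\Delta)\ \ge\ \sum_i(1+1/u_i)\,m_i, \]
then $\Delta$ can be divided into $r$ sectors so that the $i$-th one in counterclockwise order meets $(m_i,u_i)$.
\end{lemma}
\begin{proof}
Put $m=\sum_im_i$ and
\[ \Phi\ =\ m+2\sum_i m_i^{3/4}-m^{3/4}. \]
Since $m_i^{3/4}\le m_i/(200u_i)$, we have $m\le\Phi\le\sum_i(1+1/u_i)m_i\le2m$. We show by induction on $r$ that the weaker hypothesis $M:=\capa_u(\Delta)\ge\Phi$ is enough. This is clear for $r=1$.

For $r\ge2$, choose $j$ so that $m'=\sum_{i<j}m_i$ and $m''=\sum_{i>j}m_i$ are both at most $m/2$. Let $\Phi'$ and $\Phi''$ be the values of $\Phi$ for these two sublists (0 for an empty list). Then
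\begin{align*}
\Phi-(\Phi'+m_j+\Phi'')
&=(m')^{3/4}+2m_j^{3/4}+(m'')^{3/4}-m^{3/4}\\
&\ge 2^{1/4}(m'+m_j+m'')\,m^{-1/4}-m^{3/4}\ >\ 0.18\,m^{3/4}.
\end{align*}
On the other hand, $u\le m^{1/4}/200$, so $18u\sqrt\Phi<0.13\,m^{3/4}$. The function $t-18u\sqrt t$ is increasing for $t\ge81u^2$, and $M\ge\Phi\ge(200u)^4$. Therefore
\[ \Phi'+m_j+\Phi''\ \le\ \Phi-18u\sqrt\Phi\ \le\ M-18u\sqrt M. \]

Let $\phi$ be a thinnest form of $\Delta$. The quantity $\far_{\phi,u}$ is additive over sectors, varies continuously as a dividing ray rotates, and is at least $M$ on $\Delta$. We can thus divide $\Delta$ into three sectors on which it exceeds $\Phi'$, $m_j$, and $\Phi''$, respectively, by at least $6u\sqrt M$. (Omit the sector of an empty sublist.) By Observation~\ref{obs:one}, these sectors have $\capa_u$ at least $\Phi'$, $m_j$, and $\Phi''$. Apply induction to the two outer ones.
\end{proof}

The second operation moves the apex to an integer point.

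\begin{lemma}[Descending]\label{lem:descend}
Let $(m,u)$ be a demand, and suppose that $\Delta=(o,I)$ satisfies $\capa_{u+3}(\Delta)\ge(1+4/u)m$. Then there is an integer point $v$ in the interior of $\Delta$, of altitude at least $1-3/u$, such that $(v,I)$ meets $(m,u)$.
\end{lemma}
\begin{proof}
Let $M=\capa_{u+3}(\Delta)$, and let $\phi$ be a thinnest form. By (P1), $w(\Delta)\ge u+3$. Scale $\Delta$ about $o$ by $3/w(\Delta)$, and take an integer point $v$ in the interior of this copy, using Fact~\ref{fact:basic}(a). Then $|\phi(v-o)|\le3$, and the altitude of $v$ is at least $u/(u+3)\ge1-3/u$.

Consider the affine map that fixes $I$ pointwise and sends $o$ to $v$. It multiplies areas by the altitude of $v$. If it sends $z\in\Delta$ to $z'$, then $(z'-v)-(z-o)=\tau(o-v)$ for some $\tau\in[0,1]$, and so $|\phi(z'-v)|\ge|\phi(z-o)|-3$. Hence $\far_{\phi,u}(v,I)\ge Mu/(u+3)$. Observation~\ref{obs:one} and $\sqrt M\ge(200u)^2$ now give
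\[
\capa_u(v,I)\ \ge\ \frac{Mu}{u+3}-6(u+3)\sqrt M
\ \ge\ M\Bigl(\frac u{u+3}-\frac1{20u}\Bigr)\ \ge\ \frac{Mu}{u+4}\ \ge\ m.\qedhere
\]
\end{proof}

After these two operations, the new apexes can be joined to the old one and to their neighbors without disturbing the new triangles.

\begin{lemma}\label{lem:fan}
Let $\Delta$ be divided into consecutive sectors $(o,I_1),\ldots,(o,I_r)$, and let $v_i$ be interior to $(o,I_i)$. The segments $ov_i$ and $v_iv_{i+1}$ meet one another only at common endpoints, and their union meets each closed triangle $(v_i,I_i)$ only at $v_i$.
\end{lemma}
\begin{proof}
The path $v_1\cdots v_r$ meets each ray from $o$ at most once, which proves the first claim. Apart from its endpoints, $ov_i$ lies inside the $i$-th sector at altitudes above that of $v_i$, so it avoids all the triangles.

The segment $v_iv_{i+1}$ is interior to the union of sectors $i$ and $i+1$, so it avoids the triangles of the other sectors. Suppose it contained a second point of $(v_i,I_i)$. The ray from $v_i$ through $v_{i+1}$ would then stay in $(v_i,I_i)$ until it reached the base. This would put $v_{i+1}$ in sector $i$, a contradiction. The argument for $(v_{i+1},I_{i+1})$ is symmetric.
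\end{proof}

\section{Straight-Line Drawings of Arbitrary Trees}\label{sec:general}

\subsection{Preliminaries}

Root the tree $T$ anywhere. The \emph{Strahler number} $\sigma(v)$ of a leaf is 1. For any other node, let $s$ be the maximum over its children. Then $\sigma(v)=s$ if just one child attains $s$, and $\sigma(v)=s+1$ otherwise. By induction, the subtree at $v$ has at least $2^{\sigma(v)}-1$ nodes. For a rooted forest $F$, let $|F|$ be its size and $\sigma(F)$ its largest Strahler number, with $\sigma(\emptyset)=0$.

Put $D=\sigma(T)$. This is the \emph{rooted pathwidth} of Biedl~\cite{Bie}, who shows that $D\le2p+1$. In particular, $D\le3p$.

The maximal paths on which $\sigma$ is constant are called \emph{spines}; they partition the nodes, and each runs downward. The \emph{side forest} $F_v$ of a node $v$ consists of the subtrees at those children of $v$ that are not on its spine. The \emph{level} and \emph{weight} of $v$ are $\ell(v)=\sigma(F_v)$ and $n(v)=1+|F_v|$. They satisfy
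\begin{equation}\label{eq:level}
\ell(v)<\sigma(v)\qquad\text{and}\qquad n(v)\ge2^{\ell(v)}.
\end{equation}
The \emph{top spines} of a forest $F$ are those starting at its roots. The weights of their nodes sum to $|F|$.

At level $d$ we will allow a relative loss of $O(1/q_d)$, where
\begin{equation}\label{eq:q}
q_d=\min\{(d+1)^2,\,D\},\qquad\text{so that}\qquad \sum_{d=0}^{D-1}\frac1{q_d}\le\frac{\pi^2}6+1<3.
\end{equation}

\subsection{The general algorithm}

We say that a forest $F$ \emph{hangs in} a triangle if its nodes can be placed at interior integer points so that the edges of $F$, together with the segments from the apex to the roots, meet only at common endpoints. Define
\[
u_d=q_d+3d,\qquad c_d=c\prod_{j<d}(1+9/q_j).
\]
Here $c$ is an absolute constant with $c\,2^d\ge\bigl(200((d+1)^2+3d+3)\bigr)^4$ for all $d\ge0$. By \eqref{eq:q}, $u_D=4D$ and $c_D\le e^{27}c$.

\begin{lemma}\label{lem:hang}
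Let $0\le d\le D$. Every forest $F$ with $\sigma(F)\le d$ hangs in every triangle $\Delta$ with $\capa_{u_d}(\Delta)\ge c_d|F|$.
\end{lemma}
\begin{proof}
We use induction on $d$; the empty forest is trivial. List the nodes of the top spines as $v_1,\ldots,v_r$, one spine after another, each from top to bottom. Write $\ell_i=\ell(v_i)$, so that $\ell_i<d$. Let $o$ be the apex of $\Delta$.
\begin{enumerate}
\item Give $v_i$ the demand $(m_i,\,u_{\ell_i}+3)$, where $m_i=(1+4/u_{\ell_i})\,c_{\ell_i}n(v_i)$. It is a demand by \eqref{eq:level} and the choice of $c$. We have $u_{\ell_i}+3\le u_d$ and
\[
\sum_i\Bigl(1+\frac1{u_{\ell_i}+3}\Bigr)m_i\ \le\ \sum_i\Bigl(1+\frac9{q_{\ell_i}}\Bigr)c_{\ell_i}n(v_i)\ \le\ c_d|F|.
\]
Lemma~\ref{lem:split} therefore gives consecutive sectors $(o,I_i)$ meeting these demands.
\item The pair $(c_{\ell_i}n(v_i),u_{\ell_i})$ is also a demand. By Lemma~\ref{lem:descend}, place $v_i$ at an integer point interior to its sector so that $(v_i,I_i)$ meets this demand.
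\item By induction, hang $F_{v_i}$ in $(v_i,I_i)$.
\end{enumerate}
Each remaining segment joins $o$ to some $v_i$, or $v_i$ to $v_{i+1}$. Lemma~\ref{lem:fan} shows that these create no crossings.
\end{proof}

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that every tree of size $n$ and pathwidth $p$ has a straight-line drawing in every convex set $K$ with $|K|\ge Cn$ and $w(K)\ge Cp$.
\end{theorem}
\begin{proof}
Let $\Delta$ be a triangle of largest area in $K$, with any apex. By maximality, $K$ lies in the triangle whose side midpoints are the corners of $\Delta$. Thus $|\Delta|\ge|K|/4$ and $w(\Delta)\ge w(K)/2$. For large $C$ we get $w(\Delta)\ge8u_D$ and $|\Delta|\ge2c_Dn$, so $\capa_{u_D}(\Delta)\ge c_Dn$ by (P2). Hang $T$ in $\Delta$ by Lemma~\ref{lem:hang}, and erase the segment to the apex.
\end{proof}

The rectangle $[1,W]\times[1,H]$ has area $(W-1)(H-1)$ and lattice width $\min\{W,H\}-1$. Enlarging $C$ and recalling the lower bounds from the introduction, we obtain:

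\begin{corollary}
Every tree of size $n$ and pathwidth $p$ has a straight-line drawing on every $W\times H$ grid with $WH\ge Cn$ and $\min\{W,H\}\ge Cp$. For each $W\ge Cp$, the least feasible height is $\Theta(n/W+p)$.
\end{corollary}

\begin{corollary}
For any $\log n\le A\le n/\log n$, every tree of size $n$ has a straight-line drawing with width $O(A)$ and height $O(n/A)$.
\end{corollary}

\noindent{\em Remarks.}
Theorem~\ref{thm:general} is tight for every convex set and every tree other than a path. Suppose such a tree is drawn in $K$. Its nodes are not collinear, so Pick's formula gives $|K|\ge n/2-1\ge n/4$. A unimodular map turns the level lines of a thinnest form into rows, and the drawing then occupies between 2 and $w(K)+1$ rows. Hence $w(K)\ge\max\{1,p-1\}\ge p/2$ by~\cite{FLW}.

Our constants are very large, and we have not tried to reduce them.

\section{Straight-Line Order-Preserving Drawings of Arbitrary Trees}\label{sec:ordered}

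The algorithm above puts a whole side forest on one side of its spine. An ordered tree may need both sides. We can use both by letting the spine descend toward the base, but it must then return before it has descended too far. We describe the two steps separately.

\subsection{Going down and turning around}

\begin{lemma}\label{lem:ladder}
Let $k\ge1$ and $U\ge6k$. Let $m_0$ and $m_i^-,m_i^+$ $(1\le i\le k)$ each be at least $(200(U+3k))^4$, and let $m$ be their sum. Suppose that $\capa_{U+3k}(\Delta_0)\ge(1+9/U)^km$. Then there are integer points $P_i$ and triangles $\Delta_i^-,\Delta_i,\Delta_i^+$ $(1\le i\le k)$ such that:
\begin{itemize}
\item $P_i$ is interior to $\Delta_{i-1}$ and has altitude at least $1/2$ in $\Delta_0$;
\item the triangle with apex $P_i$ and the same base as $\Delta_{i-1}$ is divided into the sectors $\Delta_i^-,\Delta_i,\Delta_i^+$, in counterclockwise order;
\item $\Delta_i^\pm$ meets $(m_i^\pm,U)$, and $\Delta_k$ meets $(m_0,U)$.
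\end{itemize}
\end{lemma}
\begin{proof}
Put $U'=U+3(k-1)$ and $m'=(1+9/U)^{k-1}(m-m_1^--m_1^+)$. Since $(1+4/U)(1+1/U)\le1+9/U$, we can apply Lemma~\ref{lem:descend} with the demand $((1+1/U)(m_1^-+m'+m_1^+),\,U')$ to find $P_1$. Then apply Lemma~\ref{lem:split} with the demands $(m_1^-,U')$, $(m',U')$, $(m_1^+,U')$. Continue in $\Delta_1$ with $k-1$ in place of $k$. All the $P_i$ have altitude at least $(1-3/U)^k\ge1/2$.
\end{proof}

The next lemma provides a point near the base with room on both sides. It may waste most of the capacity, but it decreases $u$ only slightly.

\begin{lemma}\label{lem:turn}
Suppose that $\Delta=(o,I)$ meets the demand $(m,u)$, and let $3/u\le\eta\le1/6$. There are an interior integer point $x$ of altitude at most $\eta$ and triangles $\Gamma_1,\Gamma_2\subseteq\Delta$ with apex $x$ such that:
\begin{itemize}
\item $xo$ is a side of both, and they lie on opposite sides of it;
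\item their corners other than $x$ have altitude at least $1/2$;
\item $\capa_{(1-2\eta)u}(\Gamma_i)\ge\eta m/20$ for $i=1,2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M=\capa_u(\Delta)$, let $\phi$ be a thinnest form, and write $f(z)=\phi(z-o)$. Choose the sign of $\phi$ so that $R=\{z\in\Delta:f(z)\ge u\}$ has area at least $M/2$. Let $I'=\{t\in I:f(t)\ge u\}$ and $\Delta'=(o,I')$, so that $R\subseteq\Delta'$. Note that $6u\sqrt M\le M/20$. Observation~\ref{obs:one} thus gives $\capa_u(\Delta')>0$, and hence $w(\Delta')\ge u$.

Let $L=\max_{I'}f$, and write $u=(1-\gamma)L$ with $0<\gamma<1$. Every point of $R$ has altitude at most $\gamma$, so $|R|\le2\gamma|\Delta'|$. Thus
\[ |\Delta'|\ \ge\ \max\{M/2,\ M/(4\gamma)\}. \]

Scale $\Delta'$ by $\eta$ about the midpoint of $I'$. The copy has lattice width at least 3; let $x$ be an integer point in its interior. The altitude of $x$ is at most $\eta$. Since $f\ge0$ on $\Delta'$,
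\[ f(x)\ \ge\ (1-\eta)(L+u)/2\ =\ (1-\eta)(1-\gamma/2)L. \]
Let $z_1,z_2$ be the ends of $I'$, and let $\Gamma_i$ have corners $x$, $o$, and $(o+z_i)/2$. The barycentric coordinates of $x$ in $\Delta'$ at $z_1$ and $z_2$ are both at least $(1-\eta)/2$. Therefore $|\Gamma_i|\ge(1-\eta)|\Delta'|/4\ge|\Delta'|/5$.

Put $\delta=\gamma/4+\eta$. Then $\delta<1$ and $\delta^2\ge\gamma\eta$. On the copy of $\Gamma_i$ scaled by $\delta$ about $o$ we have $f\le\delta L$, and
\[
f(x)-\delta L-(1-2\eta)u\ \ge\ \gamma\,(1/4-3\eta/2)\,L\ \ge\ 0.
\]
The whole copy thus counts toward $\far_{\phi,(1-2\eta)u}(\Gamma_i)$, which is consequently at least $\delta^2|\Gamma_i|\ge\eta M/20$. Also $|\Gamma_i|-6u\sqrt M\ge M/10-M/20=M/20$. Observation~\ref{obs:one} finishes the proof.
\end{proof}

\subsection{The general algorithm}

An ordered forest \emph{hangs in order} in a triangle if it hangs there so that the edge order at each node is preserved, and the roots are seen from the apex counterclockwise in their given order. At a root, the segment to the apex counts as the parent edge.

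We keep $q_d$ from \eqref{eq:q}, but redefine
\[
u_d=24\,q_d^3\prod_{j<d}(1+1/q_j),\qquad c_d=c\prod_{j<d}e^{250/q_j},
\]
for a sufficiently large absolute constant $c$. For $d\le D$, we have $u_d\le24e^3q_d^3$ and $c_d\le e^{750}c$.

\begin{lemma}\label{lem:hang2}
Let $0\le d\le D$. Every ordered forest $F$ with $\sigma(F)\le d$ hangs in order in every triangle $\Delta$ with $\capa_{u_d}(\Delta)\ge c_d|F|$.
\end{lemma}
\begin{proof}
We use induction on $d$; the empty forest is trivial. Let $o$ be the apex of $\Delta$. All altitudes below refer to $\Delta$.

We regard each node of a top spine as having two spine edges. At the first node one of them is the segment to $o$, and at the last node one is a dummy edge that is not drawn. These two edges cut the side forest of the node into two ordered forests.

\medskip\noindent{\em Runs and legs.}
Cut each top spine greedily, from the top, into \emph{runs}. The level of a run is the largest level of its nodes. Close a run as soon as its length reaches $2q_\ell^2+2$, where $\ell$ is its current level. This threshold never decreases as the run grows. Hence a run of level $\ell$ has exactly $2q_\ell^2+2$ nodes, except that the last run of a spine may have fewer.

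Fix a run of level $\ell<d$ and total weight $N$. By \eqref{eq:level}, $N\ge2^\ell$. Write
\[
q=q_\ell,\quad J=2q^2+2,\quad \eta=\frac1{6q},\quad U=\frac{u_\ell}{1-2\eta},\quad \mu=(200(U+3J))^4.
\]
From $J\le4q^2$, $u_\ell\ge24q^3$, and $1/(1-2\eta)\le1+1/(2q)$, we get
\[
U\ge6J,\qquad \eta\ge3/U,\qquad U+3J\le(1+1/q)u_\ell\le u_d.
\]
Moreover, $q$ and $\mu$ are bounded by fixed polynomials in $\ell$. We may therefore choose $c$ so that $9q^2\mu\le c_\ell N/q$ always holds.

The last run of a spine forms a single \emph{leg}, read from top to bottom. Any other run $v_1,\ldots,v_J$ is cut further. Its $2q^2$ inner nodes form $q^2$ disjoint consecutive pairs, so some pair $x=v_j$, $x'=v_{j+1}$ has total weight at most $N/q^2$. The run then has two legs:
\[
v_1,v_2,\ldots,v_{j-1}\ \text{ with \emph{foot} }x,
\qquad\text{and}\qquad
v_J,v_{J-1},\ldots,v_{j+2}\ \text{ with foot }x'.
\]
The first node listed in a leg is its \emph{head}. At each node of a leg, call the spine edge toward the next listed node (or the foot, or the dummy) the \emph{lower} edge, and call the other one the \emph{upper} edge. At the $i$-th node, let $F_i^-$ and $F_i^+$ be the two parts of the side forest, named so that the counterclockwise order is: upper edge, $F_i^-$, lower edge, $F_i^+$.

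\medskip\noindent{\em Demands.}
For a leg with $k$ nodes, put
\[
m_i^\pm=\frac{c_\ell|F_i^\pm|}{(1-2\eta)^2}+\mu,\qquad m_0=\frac{20\,c_\ell N}{\eta q^2}+\mu,
\]
and let $m$ be the sum of these $2k+1$ numbers. Give the leg the demand $((1+9/U)^km,\ U+3k)$.

The term $\mu$ occurs at most $2J+1\le9q^2$ times in a run. So the values $m$ of its one or two legs add up to at most
\[
(1+2/q)\,c_\ell N+240\,c_\ell N/q+9q^2\mu\ \le\ (1+243/q)\,c_\ell N.
\]
Since $(1+1/U)(1+9/U)^J\le e^{2/q}$, the run contributes at most $e^{245/q}c_\ell N\le c_dN$ to the sum in Lemma~\ref{lem:split}. The weights of all runs add up to $|F|$, so that lemma applies.

\medskip\noindent{\em Placement.}
\begin{enumerate}
\item By Lemma~\ref{lem:split}, give every leg its own sector of $\Delta$. List the spines in the order of their roots, the runs of each spine from top to bottom, and the leg of $x$ before the leg of $x'$.
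\item Apply Lemma~\ref{lem:ladder} in the sector of each leg, and put its $i$-th node at $P_i$.
\item Shrink each $\Delta_i^\pm$ by the factor $1-2\eta$ about $P_i$. By (P3), the result has $\capa_{u_\ell}\ge c_\ell|F_i^\pm|$. Hang $F_i^\pm$ in it, in order, by induction.
\item If the leg has a foot, place it by Lemma~\ref{lem:turn}, applied to $\Delta_k$ with $(m_0,U)$ and $\eta$. The two resulting triangles have $\capa_{u_\ell}\ge\eta m_0/20\ge c_\ell N/q^2$. By induction, hang the two parts of the foot's side forest in them, in order. Use the triangle that follows the edge to $P_k$ counterclockwise for the part that follows this edge in the prescribed order.
\end{enumerate}

\noindent{\em Planarity.}
The forests from steps 3 and 4 lie in triangles with disjoint interiors. There are three other kinds of edges.

First, there are the edges within a leg or to its foot. The edge $P_iP_{i+1}$ is interior to $\Delta_i$, except at $P_i$, and it lies at higher altitude than everything else drawn in $\Delta_i$. The edge from $P_k$ to the foot is the common side of the triangles from step~4. So the drawing of each leg, with its foot and forests, is planar. It lies in the triangle spanned by the head and the base of the leg's sector.

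Second, there are the upper edges of heads. Each joins a head to $o$ or to the head of an adjacent sector. By Lemma~\ref{lem:fan}, they cross neither one another nor the drawings of the legs. They have altitude at least $1/2$ throughout.

Third, there is the edge $xx'$ of each two-legged run. It is interior to the union of that run's two sectors, and it has altitude at most $\eta$ throughout. It therefore avoids the other runs, the edges of the second kind, and the edges $P_iP_{i+1}$. It also avoids the run's forests from step~3, since the interiors of the shrunken triangles have altitude greater than $2\eta\cdot\frac12=\eta$.

It remains to compare $xx'$ with a triangle $\Gamma$ from step~4, say with apex $x$. The other corners of $\Gamma$ have altitude at least $1/4>\eta$. If $xx'$ contained a second point of $\Gamma$, the ray from $x$ through $x'$ would stay in $\Gamma$ until it reached altitude at least $1/4$. Then $x'$ would lie in $\Gamma$, although it is interior to a different sector. So $xx'$ meets $\Gamma$ only at $x$. This also covers the edge from $x$ to its leg, which is a side of $\Gamma$.

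\medskip\noindent{\em Order.}
At $P_i$, the upper edge lies outside the angle formed by $\Delta_i^-,\Delta_i,\Delta_i^+$, and the lower edge lies inside $\Delta_i$. The counterclockwise order is thus the prescribed one. At a foot, the edge to the leg separates the two triangles from step~4, and $xx'$ lies outside both, so the order is correct there too. The roots appear in the correct order at $o$ by step~1.
\end{proof}

We have $u_D=O(p^3)$ and $c_D=O(1)$. Root the ordered tree anywhere, and insert a dummy parent edge into the cyclic order at the root. The proof of Theorem~\ref{thm:general}, with Lemma~\ref{lem:hang2} in place of Lemma~\ref{lem:hang}, now gives:

\begin{theorem}
There is an absolute constant $C$ such that every ordered tree of size $n$ and pathwidth $p$ has a straight-line order-preserving drawing in every convex set $K$ with $|K|\ge Cn$ and $w(K)\ge Cp^3$.
\end{theorem}

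\begin{corollary}
For any $\log^3n\le A\le n/\log^3n$, every ordered tree of size $n$ has a straight-line order-preserving drawing with width $O(A)$ and height $O(n/A)$. In particular, it has one on an $O(\sqrt n)\times O(\sqrt n)$ grid.
\end{corollary}

\noindent{\em Remarks.}
Two questions are left open. The first is whether order-preserving drawings of linear area exist when the short side of the grid is between $p$ and $p^3$. The second is whether every rooted tree has an \emph{upward} drawing, with no child above its parent, on an $O(\sqrt n)\times O(\sqrt n)$ grid. Our drawings need not be upward, because the edges between neighboring sectors can rise as well as fall.

\end{document}
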